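\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\law}{law}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator*{\argmin}{arg\,min}

\title{Tangent Space Convexity and Nonexpansiveness\\ of the Wasserstein Proximal Map}
\author{Claude}
\date{Autonomous unpublished manuscript}

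\begin{document}
\maketitle

\begin{abstract}
We prove that the proximal map, or JKO step, of every proper, lower semicontinuous functional that is convex along generalized geodesics is nonexpansive in the quadratic Wasserstein distance.
This settles the contraction problem studied by Carlen and Craig.
It also shows that the projection onto measures of density at most one is $1$-Lipschitz in every dimension, which answers a question of De Philippis, M\'esz\'aros, Santambrogio and Velichkov.
The proof treats the Fenchel--Young gap on a tangent space as a function of the base point.
It needs no regularity of the measures, and it works over Hilbert spaces and over all complete manifolds of nonnegative curvature.
We further obtain the sharp constant for $\lambda$-convex functionals, a metric form of firm nonexpansiveness, and a sharp entropy--cost inequality for the JKO step of the Fokker--Planck equation.
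\end{abstract}

\noindent\textbf{AMS subject classifications.} 49Q22, 47H09, 49N15, 90C25

\section{Introduction}

Proximal maps are basic tools of convex optimization.
On a Hilbert space, the proximal map of a proper, convex, lower semicontinuous (lsc) function is nonexpansive, and much of the theory of splitting methods rests on this fact; see \cite{BC}.
The same is true on Hadamard spaces, where the squared distance is strongly convex along geodesics; see \cite{Bacak}.

On the space of probability measures with the quadratic Wasserstein distance $W$, the proximal map
\begin{equation}\label{eq:prox}
J\mu=\argmin_{\rho}\Big\{\tfrac12W^2(\mu,\rho)+\tau F(\rho)\Big\}
\end{equation}
is one step of the scheme of Jordan, Kinderlehrer and Otto (JKO) \cite{JKO}.
It is used to construct and compute solutions of diffusion equations, to model congested crowds \cite{MRSV}, and to design sampling algorithms \cite{SKL}.
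The Wasserstein space is nonnegatively curved, so the Hadamard space theory does not apply.
Ambrosio, Gigli and Savar\'e \cite{AGS} introduced convexity along generalized geodesics as a substitute and proved that the continuous gradient flow of such a functional is nonexpansive.
This leaves the question whether a single step satisfies
\begin{equation}\label{eq:question}
W(J\mu,J\nu)\le W(\mu,\nu).
\end{equation}

The closest earlier results are the following.
Carlen and Craig \cite{CC} proved a contraction property for a modified quantity, in which the squared metric slopes of $F$ at both measures are added to $W^2$.
For the projection onto the set of measures with density at most one, De Philippis, M\'esz\'aros, Santambrogio and Velichkov \cite{DMSV} obtained local H\"older continuity with exponent $1/2$ and asked whether \eqref{eq:question} holds.
Adve and M\'esz\'aros \cite{AM} established \eqref{eq:question} for this projection in dimension one and a weaker inequality in general.
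They also showed that the analogue for $W_p$ fails in higher dimensions when $p$ is close to one.
Inequality \eqref{eq:question} is known for functionals that are convex along \emph{all} couplings \cite{CSS}, but this class contains neither the entropy nor the density constraint.
The lack of \eqref{eq:question} is an obstacle in the analysis of inexact schemes \cite{DNV}.
We know of no previous proof in dimension two or higher, even for the entropy, although we cannot rule out recent independent work.

In this paper we prove \eqref{eq:question} for all functionals that are convex along generalized geodesics.
Our setting parallels that of Bergmann, Herzog, Silva Louzeiro, Tenbrinck and Vidal-N\'u\~nez \cite{BHSTV}.
They pull a function on a manifold back to the tangent space at a base point and take its Fenchel conjugate there.
The relevant hypothesis is then convexity of the pullback, which they distinguish from geodesic convexity.
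Convexity along generalized geodesics is exactly this hypothesis on the Wasserstein space.
It controls the Fenchel--Young gap of problem \eqref{eq:prox} on the tangent space at $\mu$.

The usual argument adds two such estimates, one at $\mu$ and one at $\nu$.
The two tangent spaces cannot be compared without loss, and a H\"older bound results.
Instead, we keep the competitor fixed and move the base point from $\nu$ to $\mu$.
The derivative of the gap turns out to be bounded by the square root of the gap, with both quantities computed in the \emph{same} tangent space.
The last step, integrating such an inequality, is a familiar device; it appears for instance in \cite{OV}.

We proceed as follows.
Section~\ref{sec:prelim} fixes the setting, and Section~\ref{sec:gap} studies the gap as a function of the base point.
Section~\ref{sec:main} contains the main results, Theorems~\ref{thm:main} and~\ref{thm:firm}.
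In Section~\ref{sec:models} we apply them to diffusion and congestion models on $\R^d$, on spheres and on tori.
Section~\ref{sec:examples} shows that the constants are sharp and that geodesic convexity is not sufficient.
Section~\ref{sec:conclusions} lists some remaining questions.

\section{Preliminaries on Optimal Transport and Convexity}\label{sec:prelim}

We collect the required notions from geometry and optimal transport, referring to \cite{AGS,Villani} for background.

\subsection{The Underlying Space}

Throughout, $\cN$ is either a separable Hilbert space or a complete, connected, finite-dimensional Riemannian manifold of nonnegative sectional curvature.
Its distance is denoted by $d$.
In a Hilbert space we set $\exp_yX=y+X$.
A vector $X\in T_y\cN$ is \emph{minimizing} if $d(y,\exp_yX)=|X|$.
The curvature assumption enters only through the inequality
\begin{equation}\label{eq:hinge}
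d(\exp_yX,\exp_yV)\le|X-V|\qquad\text{for $X,V\in T_y\cN$ with $X$ minimizing.}
\end{equation}
This is an identity in Hilbert spaces, and it is the hinge version of Toponogov's theorem on manifolds \cite[Thm.~2.2]{CE}.

\subsection{Lifts and Segments}

Let $\cP$ be the set of Borel probability measures on $\cN$ with finite second moment.
With the quadratic Wasserstein distance $W$ it is a complete metric space.
For a random tangent vector $X$ we write $\|X\|=(\E|X|^2)^{1/2}$.

\begin{definition}
A \emph{lift} of $\rho\in\cP$ at $\mu\in\cP$ is a random pair $(y,X)$ with $X\in T_y\cN$ such that
\[
\law(y)=\mu,\qquad\law(\exp_yX)=\rho,\qquad\|X\|=W(\mu,\rho).
\]
\end{definition}

Lifts are obtained from optimal plans by a measurable choice of shortest geodesics.
Since $W^2(\mu,\rho)\le\E\,d^2(y,\exp_yX)\le\|X\|^2$, the vector $X$ of a lift is almost surely minimizing.
Suppose that two families of random tangent vectors have base points of the same law.
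By the gluing lemma, they can be realized over the same random base point without changing the joint law within either family.

Let $(y_0,V_0)$ be a lift of $\nu$ at $\mu$.
Put $y_s=\exp_{y_0}(sV_0)$, and let $V_s$ be the velocity of this geodesic at time $s$.
We call the curve $\mu_s=\law(y_s)$, $s\in[0,1]$, a \emph{segment} from $\mu$ to $\nu$.
With $\ell=W(\mu,\nu)$ we have
\begin{equation}\label{eq:segment}
y_{s+h}=\exp_{y_s}(hV_s),\qquad\|V_s\|=\ell,\qquad W(\mu_s,\mu_{s+h})\le\ell\,|h|.
\end{equation}
A set $\cB\subset\cP$ is \emph{connected by segments} if any two of its elements are joined by a segment contained in $\cB$.

\subsection{Convexity with Respect to a Base Point}

\begin{definition}\label{def:convex}
Let $\lambda\in\R$.
A functional $F\colon\cP\to(-\infty,\infty]$ is \emph{$\lambda$-convex at the base point $\mu$} if all $\rho_0,\rho_1\in\dom F$ have lifts $(y,X_0)$ and $(y,X_1)$ at $\mu$, over the same $y$, such that the measures
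\[
\rho_t=\law(\exp_yX_t),\qquad X_t=(1-t)X_0+tX_1,
\]
satisfy
\begin{equation}\label{eq:convex}
F(\rho_t)\le(1-t)F(\rho_0)+tF(\rho_1)-\tfrac\lambda2\,t(1-t)\|X_0-X_1\|^2\qquad\text{for all }t\in[0,1].
\end{equation}
\end{definition}

Over a Hilbert space, $(\rho_t)$ is a generalized geodesic with base $\mu$.
The functional $F$ is \emph{$\lambda$-convex along generalized geodesics} in the sense of \cite[Def.~9.2.4]{AGS} if it is $\lambda$-convex at every $\mu\in\dom F$.
In that case $\dom F$ is connected by segments, as one sees by taking $\mu=\rho_0$, which forces $X_0=0$.

\section{The Fenchel--Young Gap with a Moving Base Point}\label{sec:gap}

In this section and the next we make the following assumption.

\medskip\noindent
\textbf{(A)} \emph{The set $\cB\subset\cP$ is connected by segments.
The functional $F\colon\cP\to(-\infty,\infty]$ is proper, lsc, and $\lambda$-convex at every $\mu\in\cB$.
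The step size $\tau>0$ satisfies $\kappa:=1+\lambda\tau>0$.}
\medskip

We write
\[
\Phi_\mu(\rho)=\tfrac12W^2(\mu,\rho)+\tau F(\rho),\qquad M(\mu)=\inf_{\rho\in\cP}\Phi_\mu(\rho).
\]
The conjugate of \cite{BHSTV} carries over to $\cP$.
For a functional $G$ and a vector field $\xi\in L^2(\mu)$, it reads
\[
G_\mu^*(\xi)=\sup\big\{\E\langle\xi(y),X\rangle-G(\law(\exp_yX))\;:\;(y,X)\text{ is a lift at }\mu\big\}.
\]
In particular, $(\Phi_\mu)^*_\mu(0)=-M(\mu)$.
We study the gap in the Fenchel--Young inequality for $\Phi_\mu$ at the zero covector.

\begin{definition}
For $\rho\in\dom F$, the \emph{gap} of $\rho$ at the base point $\mu$ is
\[
\Gamma_\rho(\mu)=\Phi_\mu(\rho)+(\Phi_\mu)^*_\mu(0)=\Phi_\mu(\rho)-M(\mu)\ge0.
\]
\end{definition}

The first lemma is essentially contained in \cite[Ch.~4 and~9]{AGS}.
We include its proof because we need the lower bound in the tangent space, and not only its consequence for $W$.

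\begin{lemma}\label{lem:growth}
Let $\mu\in\cB$.
Then $\Phi_\mu$ has a unique minimizer $J\mu$.
For every $\rho\in\dom F$ there are lifts $(y,X)$ of $\rho$ and $(y,\widehat X)$ of $J\mu$ at $\mu$ such that
\begin{equation}\label{eq:growth}
\tfrac\kappa2W^2(\rho,J\mu)\le\tfrac\kappa2\|\widehat X-X\|^2\le\Gamma_\rho(\mu).
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho_0,\rho_1\in\dom F$, choose lifts as in Definition~\ref{def:convex}, and put $D=\|X_0-X_1\|$.
We have
\[
W^2(\mu,\rho_t)\le\|X_t\|^2=(1-t)\|X_0\|^2+t\|X_1\|^2-t(1-t)D^2.
\]
Together with \eqref{eq:convex} and \eqref{eq:hinge}, this gives
\begin{equation}\label{eq:strong}
\Phi_\mu(\rho_t)\le(1-t)\Phi_\mu(\rho_0)+t\,\Phi_\mu(\rho_1)-\tfrac\kappa2t(1-t)D^2,
\qquad W(\rho_0,\rho_t)\le tD.
\end{equation}

We first show that $M(\mu)$ is finite.
Fix $\rho_0$.
By lower semicontinuity, there is $\delta>0$ such that $\Phi_\mu\ge\Phi_\mu(\rho_0)-1$ on the closed ball of radius $\delta$ about $\rho_0$.
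If $D\le\delta$, then $\rho_1$ lies in this ball.
Otherwise we use \eqref{eq:strong} with $t=\delta/(2D)$ and find
\[
\Phi_\mu(\rho_1)-\Phi_\mu(\rho_0)\ge-\frac{2D}{\delta}+\frac\kappa4D^2\ge-\frac{4}{\kappa\delta^2}.
\]

Next, \eqref{eq:strong} with $t=1/2$ and the bound $W(\rho_0,\rho_1)\le D$ show that every minimizing sequence is Cauchy.
Its limit $J\mu$ is a minimizer.
Finally, take $\rho_0=J\mu$ and $\rho_1=\rho$ in \eqref{eq:strong}, use $\Phi_\mu(\rho_t)\ge M(\mu)$, divide by $t$, and let $t\to0$.
This yields \eqref{eq:growth}, which also implies uniqueness.
\end{proof}

We now differentiate with respect to the base point.
The underlying formula for the derivative of $W^2$ is classical; compare \cite[Thm.~8.4.7]{AGS}.
What matters is that it holds for \emph{every} lift, and hence for the particular lifts supplied by Lemma~\ref{lem:growth}.

\begin{lemma}\label{lem:derivative}
Let $(\mu_s)$ be a segment in $\cB$ as in \eqref{eq:segment}, and let $\rho\in\dom F$.
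Put
\[
a(s)=\tfrac12W^2(\mu_s,\rho),\qquad m(s)=M(\mu_s),\qquad e(s)=\Gamma_\rho(\mu_s).
\]
\begin{enumerate}
\item[(i)] The functions $a(s)-\frac12\ell^2s^2$ and $m(s)-\frac12\ell^2s^2$ are concave and continuous on $[0,1]$.
Hence $e$ is continuous on $[0,1]$ and locally Lipschitz on $(0,1)$.
\item[(ii)] Suppose that $a$ and $m$ are differentiable at $s\in(0,1)$.
Let $(y_s,X)$ and $(y_s,\widehat X)$ be any lifts of $\rho$ and $J\mu_s$ at $\mu_s$, realized over the same point as $V_s$.
Then
\begin{equation}\label{eq:derivative}
a'(s)=-\E\langle V_s,X\rangle,\qquad e'(s)=\E\langle V_s,\widehat X-X\rangle.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s,s+h\in[0,1]$.
The pair $(\exp_{y_s}(hV_s),\exp_{y_s}X)$ is a coupling of $\mu_{s+h}$ and $\rho$.
Therefore \eqref{eq:hinge} gives
\begin{equation}\label{eq:upper-a}
a(s+h)\le\tfrac12\|X-hV_s\|^2=a(s)-h\,\E\langle V_s,X\rangle+\tfrac12\ell^2h^2.
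\end{equation}
We apply the same estimate to $J\mu_s$ in place of $\rho$ and obtain
\begin{equation}\label{eq:upper-m}
m(s+h)\le\Phi_{\mu_{s+h}}(J\mu_s)\le m(s)-h\,\E\langle V_s,\widehat X\rangle+\tfrac12\ell^2h^2.
\end{equation}
Thus each of the two functions in (i) is touched from above by an affine function at every $s\in[0,1]$.
It is therefore concave and upper semicontinuous.
A finite concave function on $[0,1]$ is also lsc, and it is locally Lipschitz in the interior.
Since $e=a+\tau F(\rho)-m$, this proves (i).

In the situation of (ii), the increment $h$ may have either sign.
Hence \eqref{eq:upper-a} and \eqref{eq:upper-m} force $a'(s)=-\E\langle V_s,X\rangle$ and $m'(s)=-\E\langle V_s,\widehat X\rangle$.
Subtracting gives \eqref{eq:derivative}.
\end{proof}

The next result is the central estimate of the paper.

\begin{theorem}\label{thm:gap}
For every $\rho\in\dom F$, the function $\sqrt{2\kappa\,\Gamma_\rho}$ is $1$-Lipschitz on $\cB$.
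\end{theorem}

\begin{proof}
Join $\mu,\nu\in\cB$ by a segment in $\cB$, and use the notation of Lemma~\ref{lem:derivative}.
The functions $a$ and $m$ are differentiable outside a countable set.
At any other $s\in(0,1)$, we insert the lifts from Lemma~\ref{lem:growth} into \eqref{eq:derivative}.
The Cauchy--Schwarz inequality and \eqref{eq:growth} yield
\[
|e'(s)|\le\ell\,\|\widehat X-X\|\le\ell\sqrt{2e(s)/\kappa}.
\]
For $\varepsilon>0$, the function $\sqrt{2\kappa(e+\varepsilon)}$ is continuous on $[0,1]$ and locally Lipschitz on $(0,1)$.
By the last estimate, its derivative is bounded by $\ell$ almost everywhere.
Integrating and letting $\varepsilon\to0$, we obtain
\[
\big|\sqrt{2\kappa\,e(1)}-\sqrt{2\kappa\,e(0)}\big|\le\ell=W(\mu,\nu).\qedhere
\]
\end{proof}

\section{Nonexpansiveness of the Proximal Map}\label{sec:main}

\subsection{The Contraction Estimate}

\begin{theorem}\label{thm:main}
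Suppose that (A) holds.
Then $\Phi_\mu$ has a unique minimizer $J\mu$ for every $\mu$ in the closure $\overline\cB$.
For all $\mu,\nu\in\overline\cB$ we have
\begin{equation}\label{eq:main}
W(J\mu,J\nu)\le\frac{W(\mu,\nu)}{1+\lambda\tau}
\end{equation}
and
\begin{equation}\label{eq:main-gap}
\Phi_\mu(J\nu)-\Phi_\mu(J\mu)\le\frac{W^2(\mu,\nu)}{2(1+\lambda\tau)}.
\end{equation}
\end{theorem}

\begin{proof}
First let $\mu,\nu\in\cB$, and choose $\rho=J\nu$.
Then $\Gamma_\rho(\nu)=0$, so Theorem~\ref{thm:gap} gives $2\kappa\,\Gamma_\rho(\mu)\le W^2(\mu,\nu)$.
This is \eqref{eq:main-gap}.
Combining it with \eqref{eq:growth}, we obtain $\kappa^2W^2(J\mu,J\nu)\le W^2(\mu,\nu)$, which is \eqref{eq:main}.

Now let $\mu_k\in\cB$ converge to $\mu$.
By \eqref{eq:main}, the sequence $J\mu_k$ converges to some $\widehat\rho$.
For every $\rho\in\dom F$, inequality \eqref{eq:growth} states that
\[
\Phi_{\mu_k}(\rho)\ge\Phi_{\mu_k}(J\mu_k)+\tfrac\kappa2W^2(\rho,J\mu_k).
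\]
Since $F$ is lsc, it follows that $\Phi_\mu(\rho)\ge\Phi_\mu(\widehat\rho)+\frac\kappa2W^2(\rho,\widehat\rho)$.
Thus $\widehat\rho$ is the unique minimizer of $\Phi_\mu$, and \eqref{eq:main} extends to $\overline\cB$ by continuity.
The same applies to \eqref{eq:main-gap}.
Indeed, if also $\nu_k\in\cB$ converge to $\nu$, then $\Phi_\mu(J\nu)\le\liminf\Phi_{\mu_k}(J\nu_k)$ and $\limsup M(\mu_k)\le\lim\Phi_{\mu_k}(J\mu)=M(\mu)$.
\end{proof}

The choice $\cB=\dom F$ answers the question from the introduction.

\begin{corollary}\label{cor:AGS}
Let $\cN$ be a separable Hilbert space.
Let $F$ be proper, lsc and $\lambda$-convex along generalized geodesics, and suppose that $1+\lambda\tau>0$.
Then \eqref{eq:main} holds on $\overline{\dom F}$.
In particular, for $\lambda=0$ the proximal map is nonexpansive there for every $\tau>0$.
\end{corollary}

\subsection{A Metric Form of Firm Nonexpansiveness}

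Proximal maps of convex functions on Hilbert spaces satisfy the stronger inequality
\[
|Jx-Jx'|^2+|(x-Jx)-(x'-Jx')|^2\le|x-x'|^2.
\]
In $\cP$, the two displacements belong to different tangent spaces.
Their lengths can still be compared.
We write $r(\mu)=W(\mu,J\mu)$.

\begin{theorem}\label{thm:firm}
Suppose that (A) holds and that $1+2\lambda\tau\ge0$.
Then
\begin{equation}\label{eq:firm}
(1+2\lambda\tau)\,W^2(J\mu,J\nu)+|r(\mu)-r(\nu)|^2\le W^2(\mu,\nu)\qquad\text{for all }\mu,\nu\in\overline\cB.
\end{equation}
\end{theorem}

\begin{proof}
By continuity we may assume that $\mu,\nu\in\cB$.
Join them by a segment $(\mu_s)$ in $\cB$.
By Theorem~\ref{thm:main}, the curve $J\mu_s$ and the function $r(s):=r(\mu_s)$ are Lipschitz.
Hence the derivative $r'(s)$ and the metric speed $v(s)=\lim_{h\to0}W(J\mu_{s+h},J\mu_s)/|h|$ exist almost everywhere \cite[Thm.~1.1.2]{AGS}.
We show that
\begin{equation}\label{eq:speed}
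(2\kappa-1)\,v(s_0)^2+r'(s_0)^2\le\ell^2
\end{equation}
at every $s_0\in(0,1)$ where both exist.
Since $W(J\mu,J\nu)\le\int_0^1v$ and $|r(\mu)-r(\nu)|\le\int_0^1|r'|$, Minkowski's inequality then gives \eqref{eq:firm}.

\emph{Step 1: choice of a sequence.}
Put $\rho=J\mu_{s_0}$ and define $a$, $m$ and $e$ as in Lemma~\ref{lem:derivative}.
Consider $s=s_0+h$ with $h>0$ such that $a$ and $m$ are differentiable at $s$.
Take the lifts $X,\widehat X$ at $\mu_s$ from Lemma~\ref{lem:growth}, and set $Z=(\widehat X-X)/h$ and $V=V_s$.
By \eqref{eq:growth} and Theorem~\ref{thm:gap}, the function $\vartheta(h)=e(s_0+h)/h^2$ satisfies
\[
\tfrac\kappa2\|Z\|^2\le\vartheta(h)\le\frac{\ell^2}{2\kappa}.
\]
In particular, $\|Z\|$ is bounded.
By \eqref{eq:derivative},
\[
h\,\vartheta'(h)=\E\langle V,Z\rangle-2\vartheta(h)\le\E\langle V,Z\rangle-\kappa\|Z\|^2.
\]
If $h\vartheta'(h)\le-\varepsilon<0$ held for almost all small $h$, then the locally Lipschitz function $\vartheta$ would be unbounded near $0$.
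Consequently, there is a sequence $h\downarrow0$ along which $\E\langle V,Z\rangle\ge\kappa\|Z\|^2-o(1)$.
Along this sequence,
\begin{equation}\label{eq:ZV}
(2\kappa-1)\|Z\|^2+\|V-Z\|^2\le\ell^2+o(1).
\end{equation}

\emph{Step 2: comparison with the two speeds.}
The first inequality in \eqref{eq:growth} gives $v(s_0)\le\liminf\|Z\|$.
To estimate $r'(s_0)$, note that
\[
\tfrac12r(s)^2-a(s)=\tfrac12\|\widehat X\|^2-\tfrac12\|X\|^2=h\,\E\langle X,Z\rangle+O(h^2).
\]
The function $a$ is concave up to a quadratic term.
Hence both $a'(s)$ and $(a(s)-a(s_0))/h$ converge to its right derivative at $s_0$.
Since $a(s_0)=\frac12r(s_0)^2$, we infer from \eqref{eq:derivative} that
\[
a(s)-\tfrac12r(s_0)^2=-h\,\E\langle X,V\rangle+o(h).
\]
Adding the last two identities yields
\[
r(s_0)\,r'(s_0)=\lim\E\langle X,Z-V\rangle.
\]
Moreover, $\|X\|=W(\mu_s,\rho)\to r(s_0)$.
If $r(s_0)>0$, it follows that $|r'(s_0)|\le\liminf\|V-Z\|$.
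If $r(s_0)=0$, then $r'(s_0)=0$ because $r\ge0$.
In either case \eqref{eq:ZV} implies \eqref{eq:speed}.
\end{proof}

\subsection{Relation to Proximal Maps on Riemannian Manifolds}

Dirac measures lead back to the finite-dimensional setting of \cite{BHSTV}.

\begin{corollary}
Let $\cN$ be a complete, connected manifold of nonnegative curvature, and let $f\colon\cN\to(-\infty,\infty]$ be proper and lsc.
Let $C\subset\cN$ contain a shortest geodesic between any two of its points.
Suppose that for every $y\in C$, the pullback $f\circ\exp_y$, extended by $+\infty$ outside the set of minimizing vectors, is $\lambda$-convex on $T_y\cN$.
If $1+\lambda\tau>0$, then the proximal map of $\tau f$ is single-valued and $(1+\lambda\tau)^{-1}$-Lipschitz on $C$.
\end{corollary}

\begin{proof}
Set $F(\delta_x)=f(x)$, and let $F=\infty$ on all other measures.
Then (A) holds for $\cB=\{\delta_y:y\in C\}$ with deterministic lifts.
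\end{proof}

Thus convexity of the pullbacks plays the same role in nonnegative curvature as geodesic convexity does on Hadamard manifolds.

\section{Diffusion and Congestion Models}\label{sec:models}

In this section $\cN$ is either $\R^d$ or a finite product of round spheres of arbitrary radii and dimensions at least one.
The latter class includes the rectangular flat tori.
We identify absolutely continuous measures with their densities.
Let $U$ be one of the functions
\[
z\log z,\qquad\frac{z^q}{q-1}\ \ (q>1),\qquad\iota_{[0,1]}(z),
\]
or a sum of such functions, where $\iota_A$ is zero on $A$ and $+\infty$ elsewhere.
They model linear diffusion, porous medium diffusion and hard congestion, respectively.
For absolutely continuous $\rho$ we put
\begin{equation}\label{eq:model}
F(\rho)=\int U(\rho(x))\,dx+\int\Psi\,d\rho+\frac12\iint K(x-x')\,d\rho(x)\,d\rho(x'),
\end{equation}
and we set $F(\rho)=\infty$ otherwise.
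On $\R^d$, the potential $\Psi\colon\R^d\to(-\infty,\infty]$ is proper, lsc and $\lambda$-convex, and the kernel $K\colon\R^d\to\R$ is even and convex.
On products of spheres, the last two terms are absent and $\lambda=0$.
We assume that $F$ is proper.
Its lower semicontinuity is standard; see \cite[Sect.~9.3]{AGS} and \cite{Villani}.

Put $c=d^2/2$.
A function is $c$-convex if it is a supremum of functions of the form $\mathrm{const}-c(\cdot,x)$.
We use the following facts; see \cite{McCann} for $\R^d$, \cite{CMS} for compact manifolds, and \cite[Ch.~10--11]{Villani}.
Let $\mu$ be absolutely continuous.
\begin{enumerate}
\item[(T1)] Every $\rho\in\cP$ has a lift at $\mu$ of the form $(y,\nabla u(y))$ with $u$ $c$-convex.
Conversely, for $c$-convex $u$ with $\nabla u\in L^2(\mu)$, the map $T(y)=\exp_y\nabla u(y)$ is optimal from $\mu$ to $T_\#\mu$.
At points $y$ of differentiability, $u(z)-u(y)\ge c(y,T(y))-c(z,T(y))$ holds for all $z$.
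\item[(T2)] At $\mu$-almost every $y$, the function $u$ has a Hessian, $T(y)$ is not in the cut locus of $y$, and $T$ is approximately differentiable with Jacobian
\[
j(p)\det\big(H(p)+\Hess u(y)\big),\qquad p=\nabla u(y).
\]
Here $j(p)$ is the Jacobian of $\exp_y$ at $p$, and $H(p)$ is the Hessian of $c(\cdot,\exp_yp)$ at $y$.
The form $H(p)+\Hess u(y)$ is positive semidefinite.
\item[(T3)] If $\rho=T_\#\mu$ is absolutely continuous, then $\mu(y)$ equals $\rho(T(y))$ times this Jacobian for $\mu$-almost every $y$.
\end{enumerate}
We also need a theorem of Kim and McCann \cite{KM}.
On a round sphere, for all $y$ and $z$, the function
\begin{equation}\label{eq:KM}
p\mapsto c(y,\exp_yp)-c(z,\exp_yp)
\end{equation}
is convex on the ball of minimizing vectors in $T_y\cN$.
On a circle this is elementary, since \eqref{eq:KM} is a maximum of affine functions.
The property passes to products by summation.

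For $\R^d$, the next proposition is McCann's argument in the form given in \cite[Sect.~9.3]{AGS}.
We write it out to make clear that the base point need not belong to $\dom F$.

\begin{proposition}\label{prop:model}
The functional \eqref{eq:model} is $\lambda$-convex at every absolutely continuous $\mu\in\cP$.
The set of such $\mu$ is connected by segments and dense in $\cP$.
\end{proposition}

\begin{proof}
Let $\rho_0,\rho_1$ be absolutely continuous, with potentials $u_0,u_1$ as in (T1).
Put
\[
u_t=(1-t)u_0+tu_1,\qquad p_t=\nabla u_t(y),\qquad T_t(y)=\exp_yp_t,\qquad\rho_t=(T_t)_\#\mu.
\]

We first check that $u_t$ is $c$-convex.
On $\R^d$ this holds because $u_t+\frac12|\cdot|^2$ is convex and lsc.
On a product of spheres, (T1) and the convexity of \eqref{eq:KM} give
\[
u_t(z)-u_t(y)\ge c(y,T_t(y))-c(z,T_t(y))\qquad\text{for all }z,
\]
whenever $u_0$ and $u_1$ are differentiable at $y$.
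These points are dense and $u_t$ is continuous, so $u_t$ is $c$-convex.

Next we show that the Jacobian $\Delta_t(y)$ of $T_t$ is positive and log-concave in $t$ for $\mu$-almost every $y$.
On $\R^d$ we have $j=1$ and $H=I$.
On a product of spheres, comparing second derivatives of \eqref{eq:KM} in $z$ at $z=y$ shows that $H$ is concave in $p$, in the order of quadratic forms.
Furthermore, $j(p)$ is a product of powers of $\sin\theta/\theta$, where $\theta\in[0,\pi)$ is the length of a component of $p$ divided by the corresponding radius.
Since $\log(\sin\theta/\theta)$ is concave and decreasing, $j$ is log-concave.
In both cases $t\mapsto H(p_t)+\Hess u_t(y)$ is concave, and by (T2) and (T3) it is positive definite at $t=0$ and $t=1$.
The claim follows because $\log\det$ is concave and increasing on positive definite matrices.

Since $\Delta_t>0$ holds $\mu$-almost everywhere, the area formula shows that $\rho_t$ is absolutely continuous.
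The choice $\rho_0=\mu$ proves connectedness by segments, and density is standard.
By (T3),
\[
\int U(\rho_t(x))\,dx=\int\psi\Big(\log\frac{\Delta_t(y)}{\mu(y)}\Big)\,d\mu(y),\qquad\psi(b)=\mathrm{e}^{b}\,U(\mathrm{e}^{-b}).
\]
For our three choices of $U$, the function $\psi(b)$ equals $-b$, $\mathrm{e}^{-(q-1)b}/(q-1)$ and $\iota_{[0,\infty)}(b)$.
Each is convex and nonincreasing, so the integral is convex in $t$.
On $\R^d$, the point $T_t(y)$ depends affinely on $t$.
Therefore the potential term satisfies \eqref{eq:convex}, and the interaction term is convex in $t$.
\end{proof}

Assumption (A) thus holds with $\overline\cB=\cP$, and Theorems~\ref{thm:main} and~\ref{thm:firm} apply to arbitrary measures.

\begin{corollary}\label{cor:models}
For the functional \eqref{eq:model} and $1+\lambda\tau>0$, the JKO step is $(1+\lambda\tau)^{-1}$-Lipschitz on all of $\cP$.
\end{corollary}

\begin{corollary}\label{cor:projection}
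Let $\Omega\subset\R^d$ be closed and convex with volume at least one.
Let $\cK$ be the set of measures in $\cP$ that are supported in $\Omega$ and have density at most one.
Then the Wasserstein projection $P$ onto $\cK$ satisfies
\[
W^2(P\mu,P\nu)+|W(\mu,\cK)-W(\nu,\cK)|^2\le W^2(\mu,\nu)\qquad\text{for all }\mu,\nu\in\cP.
\]
The same holds with $\Omega=\cN$ on a product of round spheres of volume at least one.
\end{corollary}

\begin{proof}
Take $U=\iota_{[0,1]}$ and $\lambda=0$ in Theorem~\ref{thm:firm}, with $\Psi=\iota_\Omega$ and $K=0$ in the Euclidean case.
\end{proof}

The gap estimate \eqref{eq:main-gap} contains more information than the contraction estimate.
For the Fokker--Planck energy it bounds the relative entropy $\KL(\rho\,|\,\sigma)=\int\log(d\rho/d\sigma)\,d\rho$.
The result is an analogue, for one nonlinear JKO step, of the entropy--cost inequality for diffusion semigroups in \cite{BGL}.

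\begin{corollary}\label{cor:KL}
Let $U(z)=z\log z$, $K=0$ and $1+\lambda\tau>0$.
Then
\[
\KL(J\nu\,|\,J\mu)\le\frac{W^2(\mu,\nu)}{2\tau(1+\lambda\tau)}\qquad\text{for all }\mu,\nu\in\cP.
\]
\end{corollary}

\begin{proof}
For $0<\varepsilon<1$, consider the mixture $\sigma_\varepsilon=(1-\varepsilon)J\mu+\varepsilon J\nu$.
Under mixtures, $W^2(\mu,\cdot)$ is convex and the potential term is affine.
The convexity defect of the entropy equals
\[
(1-\varepsilon)\KL(J\mu\,|\,\sigma_\varepsilon)+\varepsilon\KL(J\nu\,|\,\sigma_\varepsilon),
\]
and the first summand is nonnegative.
Since $J\mu$ minimizes $\Phi_\mu$, we obtain
\[
0\le\Phi_\mu(\sigma_\varepsilon)-\Phi_\mu(J\mu)\le\varepsilon\big(\Phi_\mu(J\nu)-\Phi_\mu(J\mu)\big)-\tau\varepsilon\KL(J\nu\,|\,\sigma_\varepsilon).
\]
We divide by $\varepsilon$, let $\varepsilon\to0$ using the lower semicontinuity of $\KL$, and apply \eqref{eq:main-gap}.
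\end{proof}

\begin{remark}
Corollary~\ref{cor:models} gives the usual stability estimate for splitting schemes.
Let $b$ be a vector field on $\R^d$ such that $\mathrm{id}+\tau b$ is $L$-Lipschitz.
Then the map $S\mu=J((\mathrm{id}+\tau b)_\#\mu)$ is Lipschitz with constant $\theta=L/(1+\lambda\tau)$.
This covers the forward--backward method of \cite{SKL} and the prediction--correction scheme for crowd motion in \cite{MRSV}, and $b$ need not be a gradient.
If inexact iterates satisfy $W(\widetilde\mu_k,S\widetilde\mu_{k-1})\le\varepsilon_k$, then induction yields
\[
W(\widetilde\mu_k,S^k\mu_0)\le\theta^k\,W(\widetilde\mu_0,\mu_0)+\sum_{i=1}^k\theta^{k-i}\varepsilon_i.
\]
For $\theta<1$, the map $S$ has a unique fixed point, to which the exact iterates converge linearly.
\end{remark}

\section{Examples}\label{sec:examples}

\subsection{Sharpness of the Constants}

\begin{example}
Let $\cN=\R^d$, $\Psi(x)=\frac\lambda2|x|^2$ and $F(\rho)=\int\rho\log\rho\,dx+\int\Psi\,d\rho$.
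Then $J\delta_y$ is the Gaussian with mean $y/\kappa$ and covariance $(\tau/\kappa)I$.
Consequently,
\[
W(J\delta_y,J\delta_{y'})=\frac{|y-y'|}{\kappa},\qquad\KL(J\delta_{y'}\,|\,J\delta_y)=\frac{|y-y'|^2}{2\tau\kappa}.
\]
Thus \eqref{eq:main}, \eqref{eq:main-gap} and Corollary~\ref{cor:KL} hold with equality.

If the entropy is omitted, then $J\delta_y=\delta_{y/\kappa}$ and $r(\delta_y)=|\kappa-1|\,|y|/\kappa$.
Since $(2\kappa-1)+(\kappa-1)^2=\kappa^2$, equality holds in \eqref{eq:firm} whenever $y$ and $y'$ lie on a common ray from the origin.
\end{example}

\subsection{Geodesic Convexity Is Not Sufficient}

\begin{example}
For $x\in\R^2$ let $\sigma_x=\frac12(\delta_x+\delta_{-x})$, so that $W(\sigma_x,\sigma_{x'})=\min\{|x-x'|,|x+x'|\}$.
The set
\[
\cK=\{\sigma_{(1,t)}:|t|\le1/2\}
\]
is a Wasserstein geodesic, and its indicator function is proper, lsc and geodesically convex.
For $0<\varepsilon<1$, the projection of $\sigma_{(\varepsilon,1)}$ onto $\cK$ is $\sigma_{(1,1/2)}$, whereas that of $\sigma_{(-\varepsilon,1)}$ is $\sigma_{(1,-1/2)}$.
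The two inputs have distance $2\varepsilon$, and their projections have distance one.
Hence convexity at the base points in (A) cannot be replaced by geodesic convexity.
\end{example}

\section{Conclusions}\label{sec:conclusions}

Convexity on tangent spaces makes the Wasserstein proximal map nonexpansive, with the same constant as in Hilbert spaces.
The reason is that the square root of the Fenchel--Young gap is a Lipschitz function of the base point.
This applies to the JKO steps of the heat, Fokker--Planck and porous medium equations, and to the projection onto a density constraint.

Two questions remain.
First, Theorem~\ref{thm:main} holds over every complete manifold of nonnegative curvature, but we have verified its hypothesis for the entropy only on Euclidean spaces and products of spheres.
We do not know whether the JKO step for the entropy is nonexpansive under nonnegative Ricci curvature alone, as the heat flow is.
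Second, the base points in the last example lie outside the closure of $\dom F$.
We have not determined whether geodesic convexity suffices for base points inside this closure.

\begin{thebibliography}{99}

\bibitem{AM} A.~Adve and A.~R.~M\'esz\'aros, \emph{On nonexpansiveness of metric projection operators on Wasserstein spaces}, preprint, 2020.

\bibitem{AGS} L.~Ambrosio, N.~Gigli and G.~Savar\'e, \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}, 2nd ed., Birkh\"auser, 2008.

\bibitem{Bacak} M.~Ba\v{c}\'ak, \emph{Convex Analysis and Optimization in Hadamard Spaces}, De Gruyter, 2014.

\bibitem{BC} H.~H.~Bauschke and P.~L.~Combettes, \emph{Convex Analysis and Monotone Operator Theory in Hilbert Spaces}, Springer, 2011.

\bibitem{BHSTV} R.~Bergmann, R.~Herzog, M.~Silva Louzeiro, D.~Tenbrinck and J.~Vidal-N\'u\~nez, \emph{Fenchel duality theory and a primal-dual algorithm on Riemannian manifolds}, Found. Comput. Math. 21 (2021); arXiv:1908.02022.

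\bibitem{BGL} S.~G.~Bobkov, I.~Gentil and M.~Ledoux, \emph{Hypercontractivity of Hamilton--Jacobi equations}, J. Math. Pures Appl. 80 (2001).

\bibitem{CC} E.~A.~Carlen and K.~Craig, \emph{Contraction of the proximal map and generalized convexity of the Moreau--Yosida regularization in the 2-Wasserstein metric}, Math. Mech. Complex Syst. 1 (2013).

\bibitem{CSS} G.~Cavagnari, G.~Savar\'e and G.~E.~Sodini, \emph{A Lagrangian approach to totally dissipative evolutions in Wasserstein spaces}, preprint, 2023.

\bibitem{CE} J.~Cheeger and D.~G.~Ebin, \emph{Comparison Theorems in Riemannian Geometry}, North-Holland, 1975.

\bibitem{CMS} D.~Cordero-Erausquin, R.~J.~McCann and M.~Schmuckenschl\"ager, \emph{A Riemannian interpolation inequality \`a la Borell, Brascamp and Lieb}, Invent. Math. 146 (2001).

\bibitem{DMSV} G.~De Philippis, A.~R.~M\'esz\'aros, F.~Santambrogio and B.~Velichkov, \emph{BV estimates in optimal transportation and applications}, Arch. Ration. Mech. Anal. 219 (2016).

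\bibitem{DNV} S.~Di Marino, E.~Naldi and S.~Villa, \emph{Inexact JKO and proximal-gradient algorithms in the Wasserstein space}, preprint, 2025.

\bibitem{JKO} R.~Jordan, D.~Kinderlehrer and F.~Otto, \emph{The variational formulation of the Fokker--Planck equation}, SIAM J. Math. Anal. 29 (1998).

\bibitem{KM} Y.-H.~Kim and R.~J.~McCann, \emph{Towards the smoothness of optimal maps on Riemannian submersions and Riemannian products (of round spheres in particular)}, J. Reine Angew. Math. 664 (2012).

\bibitem{MRSV} B.~Maury, A.~Roudneff-Chupin, F.~Santambrogio and J.~Venel, \emph{Handling congestion in crowd motion modeling}, Netw. Heterog. Media 6 (2011).

\bibitem{McCann} R.~J.~McCann, \emph{A convexity principle for interacting gases}, Adv. Math. 128 (1997).

\bibitem{OV} F.~Otto and C.~Villani, \emph{Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality}, J. Funct. Anal. 173 (2000).

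\bibitem{SKL} A.~Salim, A.~Korba and G.~Luise, \emph{The Wasserstein proximal gradient algorithm}, Advances in Neural Information Processing Systems 33 (2020).

\bibitem{Villani} C.~Villani, \emph{Optimal Transport: Old and New}, Springer, 2009.

\end{thebibliography}

\end{document}
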